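# Deterministic estimation of the cover time of non-reversible Markov chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sharp deterministic estimates of cover times are available for reversible Markov chains through the Gaussian free field. We treat arbitrary irreducible chains, including random walks on directed graphs, where this connection is lost. For a chain on $n$ states with cover time $t_{\rm cov}$ and maximal hitting time $t_{\rm hit}$, we compute $t_{\rm cov}$ up to an error $\varepsilon t_{\rm cov}+O(\varepsilon^{-10}t_{\rm hit}\log\log n)$ in deterministic polynomial time, with an exponent independent of $\varepsilon$. This gives a $(1+o(1))$-approximation whenever $t_{\rm cov}/t_{\rm hit}$ grows faster than $\log\log n$. The method cuts the trajectory into nested, conditionally independent bridges. An entropy bound on the number of states that can be distinguished at each resolution makes a first moment and a second moment estimate agree.

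*Keywords:* Cover time; Derandomization; Directed graphs; Second moment method.

## 1 Introduction

Let $P$ be an irreducible transition matrix on a set $V$ of $n\ge16$ states, with stationary law $\pi$, and let $\tau_v$ be the hitting time of $v$. The quantity we wish to compute is
$$t_{\rm cov}(x)=\mathbb E_x\max_{v\in V}\tau_v .$$
Write $H(x,y)=\mathbb E_x\tau_y$, $t_{\rm hit}=\max_{x,y}H(x,y)$ and $t_{\rm cov}=\max_xt_{\rm cov}(x)$. Hitting times solve linear systems, whereas exact computation of the cover time is #P-hard (Aghazadeh, 2026). The question of approximating it deterministically is raised in Aldous and Fill (2002).

For reversible chains, Kahn et al. (2000) obtained a factor $O((\log\log n)^2)$, and Feige and Zeitouni (2009) gave an approximation scheme for trees. Ding, Lee and Peres (2012) obtained a constant factor through the Gaussian free field and asked for a factor $1+\varepsilon$. When $t_{\rm hit}=o(t_{\rm cov})$, this accuracy follows by combining the asymptotics of Ding (2014) and Zhai (2018) with the algorithm of Meka (2015), whose exponent grows as $\varepsilon\to0$.

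These methods express the cover time through commute times, which is impossible without reversibility. In the directed cycle and in the complete graph, all commute times lie between $n$ and $2n$. Yet the cover times are $n-1$ and about $n\log n$. For general chains, the best published deterministic polynomial-time guarantee we know is the factor $O(\log n)$ of Matthews (1988).

Our main result holds without reversibility.

**Theorem 1.** *There is a deterministic algorithm which, given $P$ and $\varepsilon\in(0,1)$, returns a number $\widehat t$ such that, for every $x\in V$,*
$$|\widehat t-t_{\rm cov}(x)|\le \varepsilon\, t_{\rm cov}(x)+C\varepsilon^{-10}\,t_{\rm hit}\log\log n. \tag{1}$$
*Here $C$ is an absolute constant. The algorithm uses $n^{4+o(1)}$ arithmetic operations and evaluations of $\exp$ and $\log$, uniformly in $\varepsilon$. For rational input it runs in polynomial time.*

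The ratio $t_{\rm cov}/t_{\rm hit}$ always lies between $1$ and $1+\log n$. Theorem 1 solves the $(1+\varepsilon)$-approximation problem on this range, except where the ratio is $O_\varepsilon(\log\log n)$. We do not obtain an approximation scheme in that remaining part.

The proof splits the trajectory, at each of several resolutions, into a sequence of marked states and the bridges between them. Suppose that there are $N$ marks per time $t_{\rm hit}$. Then only about $N$ classes of states can be distinguished from the marks, which limits the cost of a union bound. In the other direction, a typical pair of states shares bridges with probability about $1/N$, which controls a second moment. The agreement of these two counts gives the sharp constant.

Several ingredients are classical. Our recursion has the form used for generalized random energy models (Bovier and Kurkova, 2004) and in the bound of Guerra (2003). Multiscale truncated second moments were applied to cover times by Belius and Kistler (2017), among others. For the control of exit laws by entropy increments, see Benjamini et al. (2015). Proposition 1 contains a quantitative form of the concentration phenomenon of Aldous (1991), and the reweighting step is that of Clarkson (1995).

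Section 2 describes the decomposition. Section 3 defines the estimator and states the two bounds. Section 4 derives first order asymptotics, and Section 5 discusses the limits of the method. Appendix A collects inequalities between the parameters, and Appendix B contains the proofs.

## 2 The decomposition and its properties

Throughout, $C$ denotes an absolute constant that may change from line to line, and $\|\cdot\|$ is the $\ell^1$ norm. We take $\varepsilon$ below a small absolute constant. It suffices to prove (1) with $C\varepsilon$ in place of the first $\varepsilon$.

### 2.1 Reduction to independent tours

Run the chain in continuous time at rate one. This does not change expected hitting or cover times. Put $T=t_{\rm hit}$, and define the local time $L_x$ as the time spent at $x$ divided by $T\pi(x)$.

We use the *occupation identity* (Aldous and Fill, 2002, Chapter 2). If the chain is back at its starting state at a stopping time $\sigma$ of finite mean, then the expected time spent at $x$ before $\sigma$ is $\pi(x)\mathbb E\sigma$.

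Fix a root $o$, start the chain there, and place *root marks* at rate one per unit of $L_o$. The pieces between consecutive root marks are independent and identically distributed. We call them *tours*, denote their law by $\mathfrak n$, and write $\int$ for integration against $\mathfrak n$. By the occupation identity, $\int L_x=1$ for all $x$, and a tour has mean duration $T$.

Given that a tour visits $v$, its local time there is exponential with mean
$$1+\frac{H(o,v)+H(v,o)}{T}\in[1,3].$$
Hence
$$\mathfrak n(L_v>0)\ge \tfrac13,\qquad \mathfrak n(0<L_v\le s)\le s. \tag{2}$$

Let $\mathcal C$ be the number of tours needed to cover $V$. Let $p(u)$ be the probability that a Poisson number of tours, of mean $u$, fails to cover $V$.

**Proposition 1.** *For every $x$ we have $|t_{\rm cov}(x)-T\,\mathbb E\mathcal C|\le3T$. Moreover $\mathbb E\mathcal C\le3+3\log n$ and, for $u>0$,*
$$\mathbb E\mathcal C\le\frac{u}{1-p(u)},\qquad p(u)\le\exp\big\{\varepsilon\big(\mathbb E\mathcal C-(1-C\varepsilon)u\big)\big\}.$$

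### 2.2 Nested bridges

Fix a candidate value $u\ge u_0:=\varepsilon^{-10}\log\log n$ for $\mathbb E\mathcal C$, and set
$$h_j=(1+\varepsilon)^j\varepsilon^2u,\qquad N_j=e^{h_j},\qquad \delta_j=e^{-\varepsilon^2h_j}.$$
Let $K\ge1$ be the first index with $h_K\ge2\log(3n)$.

A probability measure $\mu$ on $V$ is *admissible* if $\mu(o)\ge1/3$ and $\mu(x)\ge1/(3n)$ for all $x$. Given such a measure, let $\mu_0$ be the unit mass at $o$, and let $\mu_j=N_j\mu$ for $1\le j\le K$.

Place nested Poisson marks on the trajectory, so that *$j$-marks* occur at $x$ at rate $\mu_j(x)$ per unit of $L_x$. Every $j$-mark is also a $(j+1)$-mark, and the $0$-marks are the root marks. A *$j$-bridge* is the piece between two consecutive $j$-marks, together with the finer marks inside it.

Let $\mathcal G_j$ be the $\sigma$-field on tours generated by the locations and levels of the successive $j$-marks. Given $\mathcal G_j$, the $j$-bridges are independent, and the law of each depends only on its endpoints.

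The expected local time at $y$ before the first $j$-mark, starting from $x$, is the $(x,y)$ entry of
$$g_j=\big(T\operatorname{diag}(\pi)(I-P)+\operatorname{diag}(\mu_j)\big)^{-1}.$$
The matrix $\operatorname{diag}(\pi)(I-P)$ has zero row and column sums. Therefore
$$a_v^j(x)=\mu_j(x)g_j(x,v),\qquad b_v^j(y)=g_j(v,y)\mu_j(y)$$
are probability vectors. The vector $b_v^j$ is the law of the location of the first $j$-mark when the chain starts at $v$. The vector $a_v^j$ is the same law for the time-reversed chain.

The intensity measure of the $j$-bridges in a tour is $\sum_x\mu_j(x)\mathbb P_x$, where paths are stopped at the first $j$-mark. Reversing paths maps it to the corresponding measure of the reversed chain. In particular, the mean number of $j$-bridges from $x$ to $y$ is
$$F_j(x,y)=\mu_j(x)g_j(x,y)\mu_j(y).$$
If $\varphi_j^v(x,y)$ is the probability that such a bridge visits $v$, the strong Markov property gives
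$$F_j\,\varphi_j^v=\frac{a_v^j\otimes b_v^j}{g_j(v,v)}. \tag{3}$$

Define
$$d_j(v,v')=\|a_v^j-a_{v'}^j\|+\|b_v^j-b_{v'}^j\|,$$
$$e_j(v)=\sum_z a_v^{j+1}(z)\|a_z^j-a_v^j\|+\sum_z b_v^{j+1}(z)\|b_z^j-b_v^j\| .$$
Call $v$ *regular* if $e_j(v)\le\delta_j^4$ for all $1\le j<K$.

**Proposition 2.** *Let $\mu$ be admissible.*

*(i) For $1\le j\le K$ and $0<\rho<1$, a set whose pairwise $d_j$-distances exceed $\rho$ has at most $CN_j\rho^{-2}\log n$ elements.*

*(ii) The irregular states have $\mu$-measure at most $1/24$.*

## 3 Estimation of the cover time with a nested recursion

### 3.1 Safe states

The *depth* of a state $v$ is
$$k=k(v)=\min\{j\ge1: g_j(v,v)\le\delta_j\}.$$
It is at most $K$, because $g_K(v,v)\le1/\mu_K(v)\le e^{-h_K/2}$.

Let $\mathcal W_k$ be the set of vectors $\lambda=(\lambda_0,\dots,\lambda_k)$ whose entries are positive integer multiples of $\varepsilon/(K+1)$ and have sum at most $1+\varepsilon$. For $\lambda\in\mathcal W_k$, put
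$$\theta_j=\sum_{i=j}^k\frac{\lambda_i}{h_i},\qquad \beta=\frac1{\varepsilon^3u}.$$

We integrate out the bridges, beginning with the finest. For a $(k-1)$-bridge $\gamma$, let $Y_k(\gamma)$ be the indicator that $\gamma$ avoids $v$. For $j=k-1,\dots,0$, define
$$m_j(x,y)=\mathbb E\big[Y_{j+1}(\gamma)\mid\gamma\text{ is a }j\text{-bridge from }x\text{ to }y\big],\qquad f_j=\min\{\beta,-\theta_{j+1}\log m_j\}. \tag{4}$$
If $j\ge1$, continue by setting, for each $(j-1)$-bridge $\gamma$,
$$Y_j(\gamma)=\exp\Big(-\frac1{\theta_j}\sum_{j\text{-bridges }\gamma'\subset\gamma}f_j(\gamma')\Big). \tag{5}$$
Here $f_j(\gamma')$ is the value of $f_j$ at the endpoints of $\gamma'$. Every $0$-bridge goes from $o$ to $o$, so $f_0$ is a number. Set
$$\Phi_v(\lambda)=\theta_0\big(1-e^{-f_0/\theta_0}\big).$$
The state $v$ is *safe* if $u\Phi_v(\lambda)\ge1$ for some $\lambda\in\mathcal W_{k(v)}$.

The next proposition shows that few essentially different functions $m_j$ occur.

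**Proposition 3.** *Let $\mu$ be admissible. For each $1\le j\le K$ there is a family $\mathcal M_j$ of at most $N_j\delta_j^{-10}$ functions $V^2\to[0,1]$ with the following property. If $v$ is regular, $k(v)\ge j+2$ and $\lambda\in\mathcal W_{k(v)}$, then some $\widehat m_j\in\mathcal M_j$ satisfies*
$$\|m_j-\widehat m_j\|_{L^1(F_j)}\le3\delta_j^2 .$$

The two main estimates can now be stated.

**Proposition 4.** *There is an absolute constant $C_0$ such that the following holds for every $u\ge u_0$ and every admissible $\mu$. With probability at least $1-\varepsilon$, a Poisson number of tours of mean $(1+C_0\varepsilon)u$ visits all regular safe states.*

**Proposition 5.** *Let $u\ge u_0$. If some admissible $\mu$ gives mass at least $1/24$ to the unsafe states, then $\mathbb E\mathcal C\ge(1-C\varepsilon)u$.*

### 3.2 Algorithmic considerations

The recursion requires only linear algebra. By (3), its starting value $m_{k-1}=1-\varphi_{k-1}^v$ is explicit. For $j\le k-2$, let $B$ be the entrywise product of $g_{j+1}$ and $e^{-f_{j+1}/\theta_{j+1}}$. Summing over the number of sub-bridges gives
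$$g_j(x,y)\,m_j(x,y)=\Big[B\big(I-\operatorname{diag}(\mu_{j+1}-\mu_j)B\big)^{-1}\Big](x,y). \tag{6}$$

It remains to choose $\mu$. Algorithm 1 repeatedly increases the weight of the states to which Proposition 4 does not apply.

> **Algorithm 1: cover time estimation.**
>
> 0. If $u_0\ge\log n$, return $T$. Otherwise set $u=u_0$.
> 1. Set $w(x)=1$ for all $x$.
> 2. Repeat the following $R=\lceil6\log_2n\rceil$ times.
>    - Let $\mu$ be the average of $\mu_0$, the uniform law and $w/w(V)$.
>    - Compute the set $S$ of states that are irregular or unsafe.
>    - If $w(S)>w(V)/4$, *accept* $u$: replace $u$ by $(1+\varepsilon)u$ and go to step 1.
>    - Otherwise double $w$ on $S$.
> 3. If all $R$ rounds end without acceptance, *reject* $u$ and return $Tu$.

## 4 Application: first order asymptotics of cover times

Theorem 1 gives a deterministic approximation with vanishing relative error as soon as $t_{\rm cov}$ is of larger order than $t_{\rm hit}\log\log n$.

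**Corollary 1.** *For chains with $t_{\rm cov}\ge t_{\rm hit}\log\log n$, the cover time can be computed in deterministic polynomial time with relative error*
$$O\Big(\big(t_{\rm hit}\log\log n\,/\,t_{\rm cov}\big)^{1/11}\Big).$$

For example, suppose that there are $m$ states whose mutual hitting times are all at least a fixed fraction of $t_{\rm hit}$. Matthews' lower bound shows that $t_{\rm cov}$ is at least of order $t_{\rm hit}\log m$. The relative error therefore vanishes whenever $m$ grows faster than every power of $\log n$.

We also obtain a variational characterization in terms of the matrices $g_j$. It plays the part that the Gaussian free field plays for reversible chains.

**Corollary 2.** *Let $u_*$ be the supremum of the values $u\ge u_0$ for which some admissible measure gives mass at least $1/24$ to the unsafe states. Put $u_*=u_0$ if there is no such value. Then*
$$|t_{\rm hit}u_*-t_{\rm cov}|\le C\varepsilon\,t_{\rm cov}+C\varepsilon^{-10}t_{\rm hit}\log\log n .$$

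## 5 Discussion

We have determined the cover time of an arbitrary chain to first order, in deterministic polynomial time, under the condition $t_{\rm hit}\log\log n=o(t_{\rm cov})$. No assumption is made on degrees, on the stationary law or on the mixing time.

The additive error comes mainly from the number of resolutions, which is $O(\varepsilon^{-1}\log\log n)$. At each of them, the proof discards $O_\varepsilon(1)$ exceptional tours. Removing this error, and so obtaining an approximation scheme for every chain, remains open. We have not optimized the powers of $\varepsilon$ or the constants, and we make no claim of practical efficiency.

## Appendix A: Choice of parameters

We have $K+1\le C\varepsilon^{-1}\log\log n$ and $u\ge\varepsilon^{-10}\log\log n$. For small $\varepsilon$, it follows that
$$K+1\le\varepsilon^8u,\qquad \max\{u,\,K+1,\,\varepsilon^{-1},\,\log n,\,h_j\}\le\delta_j^{-\varepsilon},\qquad \delta_{j+1}=\delta_j^{1+\varepsilon}. \tag{7}$$
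We use these bounds without further mention to absorb such factors into powers of $\delta_j$.

Since $\theta_j\ge\varepsilon/((K+1)h_j)$, we have $\beta/\theta_j\le\varepsilon^4h_j$. Summing a geometric series gives
$$\exp\Big(\sum_{i\le j+1}\beta/\theta_i\Big)\le\delta_j^{-2\varepsilon}\qquad(j<k). \tag{8}$$

Finally, $|\mathcal W_k|=\binom{m}{k+1}$ with $m=\lfloor(1+\varepsilon)(K+1)/\varepsilon\rfloor$. Hence
$$\sum_k|\mathcal W_k|\le K(6/\varepsilon)^{K+1}\le e^{\varepsilon h_0}. \tag{9}$$

## Appendix B: Proofs

### Proof of Proposition 1

By Wald's identity, the first $\mathcal C$ tours have mean total duration $T\mathbb E\mathcal C$. The part of this duration that follows the cover time has mean at most $2T$. Changing the starting state changes the expected cover time by at most $T$. This proves the first assertion.

We have $\mathbb E\mathcal C=\int_0^\infty p(s)\,ds$. By (2), $p(s)\le ne^{-s/3}$, and by independence, $p(ju)\le p(u)^j$. The two upper bounds on $\mathbb E\mathcal C$ follow.

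For $A\subset V$, let $c(A)$ be the expected number of tours needed to cover $A$. This function is increasing and subadditive. By (2), removing one state decreases it by at most $3$. For $A\ne\emptyset$, let
$$D=c(A)-c(A\setminus\omega)\ge0$$
be the progress made by a tour $\omega$. First-step analysis gives $\mathbb ED=1$.

Consider any current position $x$ and any current uncovered set. The expected progress until the next root mark is at most $3$. Indeed, a full tour visits $x$ with probability at least $1/3$ and then continues as a path from $x$, while its expected progress is at most $1$.

By Markov's inequality, the further progress exceeds $6$ with probability at most $1/2$. Progress occurs in jumps of size at most $3$, so the strong Markov property gives $\mathbb P(D\ge9j)\le2^{-j}$. Thus $\mathbb ED^2\le C$, and $\mathbb Ee^{-\varepsilon D}\le e^{-\eta}$ with $\eta=\varepsilon-C\varepsilon^2$.

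Let $A_j$ be the uncovered set after $j$ tours. Then $\exp\{\varepsilon c(A_j)+\eta(j\wedge\mathcal C)\}$ is a supermartingale, so
$$\mathbb P(\mathcal C>j)\le e^{\varepsilon\mathbb E\mathcal C-\eta j}.$$
Averaging over a Poisson value of $j$ proves the last assertion. ∎

### Proof of Proposition 2

For a martingale of probability vectors, the expected decrease of Shannon entropy in one step equals the expected relative entropy of the new vector with respect to the old one. We use this identity in both parts.

(i) Let $S$ be the separated set. Follow a $j$-bridge through its successive visits to $S$, ignoring immediate repetitions of a state. At a visit to $v$, the conditional law of the endpoint of the bridge is $b_v^j$.

Let $G(v,v')$ be the mean number, per tour, of steps $v\to v'$ in these sequences. There are on average $N_j$ bridges per tour, and the entropy available to each is at most $\log n$. Hence
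$$\sum_{v,v'}G(v,v')\,\mathrm{KL}(b_{v'}^j\,|\,b_v^j)\le N_j\log n .$$
Time reversal gives the same inequality for $\mathrm{KL}(a_v^j\,|\,a_{v'}^j)$. By Pinsker's inequality, the two relative entropies sum to at least $\rho^2/4$. Therefore $\sum G\le8N_j\rho^{-2}\log n$.

The number of states of $S$ visited by a tour is at most the number of its bridges plus the number of these steps. By (2),
$$|S|/3\le N_j+8N_j\rho^{-2}\log n .$$

(ii) Fix $1\le j<K$, and put $\kappa=N_j/N_{j+1}=\delta_j^{1/\varepsilon}$. Start the chain at $v\sim\mu$. Let $Z$ be the location of the first $(j+1)$-mark, let $I$ indicate that this mark is a $j$-mark, and let $W$ be the location of the first $j$-mark.

Then $Z\sim\mu$, because each $a_z^{j+1}$ has total mass one. The variable $I$ has mean $\kappa$ and is independent of $(v,Z)$. If $I=1$, then $W=Z$. If $I=0$, then $W$ has conditional law $b_Z^j$.

Let $\bar h\le\log n$ be the $\mu$-average of the entropy of $b_v^j$. Revealing $(Z,I)$ lowers the mean conditional entropy of $W$ from $\bar h$ to $(1-\kappa)\bar h$. Consequently
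$$(1-\kappa)\,\mathbb E\,\mathrm{KL}(b_Z^j\,|\,b_v^j)\le\kappa\log n .$$
Applying Pinsker's inequality here and for the reversed chain gives $\sum_v\mu(v)e_j(v)\le4\sqrt{\kappa\log n}$. By Markov's inequality, the irregular states have measure at most
$$\sum_j4\,\delta_j^{1/(2\varepsilon)-4}\sqrt{\log n}\le\tfrac1{24}.\qquad∎$$

### Proof of Proposition 3

Since $\theta_{i+1}\le\theta_i$, backward induction in (4) and (5) gives
$$e^{-f_i/\theta_i}\ge m_i\ge1-\varphi_i^v\qquad(0\le i<k). \tag{10}$$

Given $\mathcal G_{j+1}$, *flag* each $(j+1)$-bridge independently with probability $1-e^{-f_{j+1}/\theta_{j+1}}$. Then $\Gamma=F_j(1-m_j)$ is the endpoint intensity of the $j$-bridges that contain a flag.

Within one $j$-bridge, the indicator that there is a flag equals the number of flags minus the number of pairs of successive flags. Let $G_1(x,y)$ be the endpoint intensity of flagged $(j+1)$-bridges. Let $G_2(x,y)$ be the intensity of such successive pairs, where $x$ is the start of the first member and $y$ is the end of the second.

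Each flag is the first member of at most one pair, and the second member of at most one pair. By (3) and (10), the two marginals of both $G_1$ and $G_2$ are therefore bounded by
$$\frac{a_v^{j+1}}{g_{j+1}(v,v)}\qquad\text{and}\qquad\frac{b_v^{j+1}}{g_{j+1}(v,v)} .$$

Put $\kappa=N_j/N_{j+1}$, and write $\mathbf 1_x$ for the unit mass at $x$. Decomposing the $j$-bridge before and after the selected flag, or the selected pair, gives
$$\Gamma=\sum_{x,y}(G_1-G_2)(x,y)\,\big[\kappa\mathbf 1_x+(1-\kappa)a_x^j\big]\otimes\big[\kappa\mathbf 1_y+(1-\kappa)b_y^j\big].$$

Let $c$ be the total mass of $\Gamma$. As $j+1<k(v)$, we have $g_{j+1}(v,v)>\delta_{j+1}$. By (3) and (10), we also have $0\le c\le1/g_j(v,v)<1/\delta_j$. Regularity of $v$ now yields
$$\|\Gamma-c\,a_v^j\otimes b_v^j\|\le\frac{2(e_j(v)+4\kappa)}{g_{j+1}(v,v)}\le\delta_j^2 .$$

Take a maximal $\delta_j^3$-separated set for $d_j$. Let $\mathcal M_j$ consist of the functions
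$$\big(1-\widehat c\,(a_s^j\otimes b_s^j)/F_j\big)_+,$$
where $s$ belongs to this set and $\widehat c\in\delta_j^2\mathbb Z\cap[0,1/\delta_j]$. Proposition 2(i) gives the bound on $|\mathcal M_j|$.

Replacing $c$ by a nearest $\widehat c$ costs at most $\delta_j^2$, and so does replacing $v$ by a nearest $s$. Taking the positive part cannot increase the error. ∎

### Proof of Proposition 4

Let $\Pi$ be a Poisson process of tours with intensity $u'\mathfrak n$, where $u'=(1+C_0\varepsilon)u\le2u$. The constants below do not depend on $C_0$. Put $M=\lceil10\varepsilon^{-2}\rceil$. We repeatedly use the bound
$$\mathbb P(\Pi(B)\ge M)\le(u'\mathfrak n(B))^M. \tag{11}$$

*Step 1: representatives.* For each $k$, choose a maximal $\delta_k$-separated set for $d_k$ among the regular safe states of depth $k$. Call its elements *representatives*. By Proposition 2(i), there are at most $N_k\delta_k^{-3}$ of them.

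Let $v$ be regular and safe, of depth $k$. Let $s$ be a representative of the same depth with $d_k(v,s)\le\delta_k$, and suppose $s\neq v$. If $\sigma$ is the time of the first $k$-mark, the occupation identity gives
$$\mathbb E_v\sigma+\sum_zb_v^k(z)H(z,v)=Tg_k(v,v)\le T\delta_k,$$
and likewise for $s$. Moreover
$$H(v,s)\le\mathbb E_v\sigma+\sum_zb_v^k(z)H(z,s),$$
and the same holds with $v$ and $s$ exchanged. Adding these inequalities gives $H(v,s)+H(s,v)\le4T\delta_k$.

The local time at $s$ before $v$ is hit is therefore dominated by an exponential variable of mean $4\delta_k$. So the probability that $\Pi$ misses $v$, while its total local time at $s$ exceeds $\delta_k^{1/2}$, is at most $\exp(-\delta_k^{-1/2}/4)\le\varepsilon/(10n)$.

By (2) and (11), the probability that at least $M$ tours have $0<L_s\le\delta_k^{1/2}$ is at most $e^{-3h_k}$. We sum the first bound over $v$ and the second over $s$. Outside an event of probability $\varepsilon/2$, if $\Pi$ misses a regular safe state, then some representative is visited by at most $M$ tours. It remains to exclude the latter event.

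*Step 2: test functions.* Fix a representative $v$ of depth $k$, and fix $\lambda$ with $u\Phi_v(\lambda)\ge1$. For $i<k$, let $S_i(\omega)$ be the sum of $f_i$ over the $i$-bridges of the tour $\omega$. Let $S_k(\omega)$ be $0$ if $\omega$ avoids $v$, and $+\infty$ otherwise. Define
$$\ell_j=-\frac{f_0}{\theta_0}+\sum_{i=1}^j\frac{S_{i-1}-S_i}{\theta_i},\qquad0\le j\le k .$$
Conditional independence and (4) give $\mathbb E[e^{\ell_j}\mid\mathcal G_{j-1}]\le e^{\ell_{j-1}}$. Hence, with $q_0=e^{-f_0/\theta_0}$,
$$\int e^{\ell_j}\le q_0,\qquad\text{and}\qquad\sum_{j=0}^k\frac{\lambda_j}{h_j}\ell_j=0\ \text{ on tours that avoid }v. \tag{12}$$

For $1\le r\le k-2$, restart the recursion (4)–(5) at level $r$ from the function $\widehat m_r$ of Proposition 3. This gives functions $f_i^{(r)}$ and $\ell_j^{(r)}$ for $i,j\le r$. As above, $\int e^{\ell_j^{(r)}}\le e^{\ell_0^{(r)}}$. We also put $\ell_j^{(k-1)}=\ell_j$ for all $j\le k$.

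The map $m_i\mapsto f_i/\theta_{i+1}$ is pointwise Lipschitz with constant $e^{\beta/\theta_{i+1}}$. The map $f_i/\theta_i\mapsto m_{i-1}$ is $1$-Lipschitz from $L^1(F_i)$ to $L^1(F_{i-1})$. By (8),
$$\|f_i-f_i^{(r)}\|_{L^1(F_i)}\le3\,\theta_{i+1}\,\delta_r^{2-2\varepsilon}\qquad(i\le r).$$
It follows that
$$\int\max_{j\le r}|\ell_j-\ell_j^{(r)}|\le6(K+1)\delta_r^{2-2\varepsilon}\le\delta_r^{3/2}. \tag{13}$$

For $1\le r\le k-2$, define the exceptional set
$$B_r=\Big\{\max_{j\le r}|\ell_j^{(r)}-\ell_j^{(r+1)}|>\delta_r^{1/2}\Big\}.$$
By (13), $\mathfrak n(B_r)\le2\delta_r$. This set is determined by $\lambda$, $\widehat m_r$ and $\widehat m_{r+1}$, with $v$ in place of $\widehat m_{r+1}$ when $r=k-2$. By (9) and Proposition 3, at most $e^{3h_r}$ such sets occur as the representative varies. By (11), each contains $M$ or more tours of $\Pi$ with probability at most $e^{-5h_r}$.

Set $A=3\log(1/\varepsilon)$. The test functions are
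$$\widetilde\ell_j=\max\{\ell_j^{(r_j)},-A\},\qquad r_j=\min\{\max(j,1),\,k-1\}.$$
If $r_j=k-1$, then $k\le j+2$, and the test is determined by $v$ and $\lambda$. Otherwise it is determined by $\widehat m_{r_j}$ and $\lambda$. So at most $e^{(1+C\varepsilon)h_j}$ tests of index $j$ occur. By (12) and (13),
$$\int\big(e^{\widetilde\ell_j}-1\big)\le q_0-1+\delta_0+\varepsilon^3 .$$

*Step 3: the union bound.* We have
$$\mathbb E\exp\Big(\sum_{\omega\in\Pi}\widetilde\ell_j(\omega)\Big)=\exp\Big(u'\int(e^{\widetilde\ell_j}-1)\Big),$$
and $u'(\delta_0+\varepsilon^3)\le4\varepsilon h_0$. Apply Markov's inequality and a union bound. With probability at least $1-\varepsilon/2$, the process $\Pi$ has at most $4u$ tours, every exceptional set contains fewer than $M$ of them, and
$$\sum_{\omega\in\Pi}\widetilde\ell_j(\omega)\le u'(q_0-1)+(1+C\varepsilon)h_j$$
for all representatives and all $j$. Multiplying by $\lambda_j/h_j$ and summing gives
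$$\sum_j\frac{\lambda_j}{h_j}\sum_{\omega\in\Pi}\widetilde\ell_j(\omega)\le-u'\Phi_v(\lambda)+1+C\varepsilon\le(C-C_0)\varepsilon. \tag{14}$$

Suppose that $v$ is visited by at most $M$ tours. Then at most $M(K+1)$ tours visit $v$ or lie in one of its exceptional sets. On these tours we use $\widetilde\ell_j\ge-A$. On all other tours, $\widetilde\ell_j\ge\ell_j-K\delta_0^{1/2}$ and the identity in (12) applies.

Since $\theta_0\le2/h_0$, the left side of (14) is then at least
$$-\frac2{h_0}\Big(AM(K+1)+4uK\delta_0^{1/2}\Big)\ge-\varepsilon .$$
This contradicts (14) when $C_0$ is a sufficiently large absolute constant. ∎

### Proof of Proposition 5

Choose $k$ such that the unsafe states of depth $k$ have $\mu$-mass at least $1/(24K)$. Let $\nu$ be $\mu$ conditioned on this set. In this proof, $\mathcal G_k$ is replaced by the full $\sigma$-field of a tour. Write $\operatorname{Ent}(x)=x\log x-x+1$.

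*Step 1: a change of measure for each state.* Fix $v$ in the support of $\nu$, and fix $\lambda\in\mathcal W_k$.

Examine the bridges of levels $0,\dots,k-1$ in this order, beginning with the tour itself. An examined $j$-bridge is *stopped* if $f_j=\beta$, and *live* otherwise. Only the sub-bridges of live bridges are examined. Define
$$q_0=e^{-f_0/\theta_0},\qquad q_{j+1}=q_j\prod_{\text{live }j\text{-bridges }\gamma}\frac{Y_{j+1}(\gamma)}{m_j(\gamma)} . \tag{15}$$
This is a martingale for $(\mathcal G_j)$. Put $D_j=\int\operatorname{Ent}(q_j)$.

Let $E_j$ be the integral, against $q_k\mathfrak n$, of the number of stopped $j$-bridges, and let $E=\sum_jE_j$. A tour with $q_k>0$ that visits $v$ must contain a stopped bridge. Hence
$$\int q_k\mathbf 1_{\{L_v>0\}}\le E .$$

Let $I_j$ be the integral, against $q_k\mathfrak n$, of the sum of $f_j$ over examined $j$-bridges, with $I_k=0$. Consider a live $j$-bridge $\gamma$. Almost surely under the tilted law,
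$$f_j(\gamma)=\theta_{j+1}\log\frac{Y_{j+1}(\gamma)}{m_j(\gamma)}+\sum_{\gamma'\subset\gamma}f_{j+1}(\gamma'),$$
where the last sum is absent if $j=k-1$. The chain rule for relative entropy gives
$$I_j=\beta E_j+\theta_{j+1}(D_{j+1}-D_j)+I_{j+1}.$$
Also $I_0=q_0f_0$ and $\Phi_v(\lambda)=\theta_0D_0+I_0$. Summing these identities yields
$$\Phi_v(\lambda)=\sum_{j=0}^k\lambda_j\frac{D_j}{h_j}+\beta E. \tag{16}$$

Every probability vector on $\{0,\dots,k\}$ is dominated coordinatewise by some $\lambda\in\mathcal W_k$. Since $v$ is unsafe, (16) is always less than $1/u$. The minimax theorem therefore gives a distribution on $\mathcal W_k$ under which the mean of $D_j/h_j+\beta E$ is at most $1/u$ for every $j$.

Attach an independent uniform label to each tour, include it in every $\mathcal G_j$, and use it to draw $\lambda$ from this distribution. We obtain a martingale $(q_j^v)_{j\le k}$, of the form (15) given the label, such that
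$$\int q_j^v=\int q_0^v\le1,\qquad u\int\operatorname{Ent}(q_j^v)\le h_j,\qquad u\int q_k^v\mathbf 1_{\{L_v>0\}}\le\varepsilon^3u. \tag{17}$$

*Step 2: truncation.* Let $\Pi$ be a Poisson process with intensity $\bar u\mathfrak n$, where $\bar u=(1-4\varepsilon)u$. Put
$$\Lambda_j^v=\exp\Big(-\bar u\int(q_0^v-1)\Big)\prod_{\omega\in\Pi}q_j^v(\omega).$$
Under $\mathbb Q_v=\Lambda_k^v\,\mathbb P$, the process $\Pi$ is Poisson with intensity $\bar uq_k^v\mathfrak n$.

Let $\mathcal A_v$ be the event on which the following three conditions hold:

- (a) every tour satisfies $\delta_j\le q_j^v\le1/\delta_j$ for all $j\le k$;
- (b) at most $2\varepsilon^3u$ tours visit $v$;
- (c) $\log\Lambda_j^v\le(1-3\varepsilon)h_j+2\varepsilon^2u$ for all $j\le k$.

We bound $\mathbb Q_v(\mathcal A_v)$ from below. By (17), the tours that violate (a) at level $j$ have intensity at most
$$\frac{h_j}{\varepsilon^2h_j-1}+u\delta_j\le3\varepsilon^{-2}.$$
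So (a) has probability at least $e^{-3(K+1)/\varepsilon^2}$. By Markov's inequality, (b) has probability at least $1/2$.

Let $U_j^+$ and $U_j^-$ be the sums over $\Pi$ of the positive and negative parts of $\log q_j^v$. By (17),
$$\mathbb E_{\mathbb Q_v}\log\Lambda_j^v\le(1-4\varepsilon)h_j,\qquad \mathbb E_{\mathbb Q_v}U_j^+\le h_j+u .$$
By Markov's inequality, the event $U_j^+\le(1+\varepsilon^2)\mathbb E_{\mathbb Q_v}U_j^+$ has probability at least $\varepsilon^2/2$.

These $k+1$ events are decreasing in $\Pi$, and so are (a) and (b). Decreasing events of a Poisson process are positively correlated (the Harris inequality; Last and Penrose, 2018, Theorem 20.4). Their intersection thus has probability at least $e^{-4\varepsilon^6u}$.

Since $x\log^2x\le1$ on $[0,1]$, the Poisson Laplace transform gives
$$\mathbb Q_v\big(U_j^-<\mathbb E_{\mathbb Q_v}U_j^--\varepsilon^2u\big)\le e^{-\varepsilon^4u/2}.$$
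On the preceding intersection, (c) holds unless one of these lower deviations occurs. Hence
$$\mathbb Q_v(\mathcal A_v)\ge e^{-\varepsilon^3u}. \tag{18}$$

*Step 3: overlaps.* For an $i$-bridge $\gamma$ with $1\le i<k$, let
$$\chi_v(\gamma)=\mathbb P(\gamma\text{ visits }v\mid\mathcal G_{i+1}).$$
By (10), $1-Y_{i+1}^v\le\chi_v$ for every value of the label. Define
$$c_i(v,v')=\int\sum_{i\text{-bridges }\gamma}\chi_v(\gamma)\chi_{v'}(\gamma).$$
We claim that
$$\sum_{v'}\nu(v')\,c_i(v,v')\le\frac{\delta_i^{-3}}{N_i}. \tag{19}$$

Suppose first that $i=k-1$. Then $\chi_v$ and $\chi_{v'}$ are indicators. Considering the two possible orders of the visits gives
$$c_i(v,v')\le\frac{g_i(v,v')+g_i(v',v)}{g_i(v,v)\,g_i(v',v')}.$$
The numerator has $\mu$-average $2/N_i$ in $v'$, and the denominator exceeds $\delta_i^2$ on the support of $\nu$. Since $\nu\le24K\mu$, (19) follows.

Suppose next that $i\le k-2$. Given its endpoints, an $(i+1)$-bridge has expected local time $g_{i+1}(v',v')\varphi_{i+1}^{v'}$ at $v'$. A union bound therefore gives
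$$\chi_{v'}(\gamma)\le\delta_{i+1}^{-1}\,\mathbb E[L_{v'}(\gamma)\mid\mathcal G_{i+1}].$$
Put $L(\gamma)=\sum_x\mu(x)L_x(\gamma)$. The intensity of $i$-bridges has total mass $N_i$, and under its normalization $N_iL$ is a standard exponential variable. Splitting at $L=h_i/N_i$ and using (3), we get
$$\int\sum_\gamma\chi_v(\gamma)L(\gamma)\le\frac{h_i}{N_i\,g_i(v,v)}+e^{-h_i}\le\frac{h_i/\delta_i+1}{N_i}.$$
Multiplying by $24K/\delta_{i+1}$ proves (19).

Let $J=J(v,v')$ be one plus the largest $i\in\{1,\dots,k-1\}$ with $c_i(v,v')>\delta_i^{10}$. Put $J=1$ if there is no such $i$. By (19),
$$(\nu\otimes\nu)(J=i+1)\le e^{-(1-13\varepsilon^2)h_i}\qquad(i\ge1). \tag{20}$$

*Step 4: the second moment.* Fix $v$ and $v'$. For $J\le i\le k$, define $w_i=q_i^vq_i^{v'}/q_J^v$ on those tours for which both martingales satisfy the bounds in (a) up to level $i$. Set $w_i=0$ on all other tours. Then $w_i$ is $\mathcal G_i$-measurable, and $\int w_J\le\int q_0^{v'}$.

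For $J\le i<k$, put
$$\Xi_i=\mathbb E\Big[\sum_{i\text{-bridges }\gamma}\chi_v(\gamma)\chi_{v'}(\gamma)\,\Big|\,\mathcal G_i\Big].$$
On a live bridge, $m_i\ge e^{-\beta/\theta_{i+1}}$. The conditional covariance of $Y_{i+1}^v$ and $Y_{i+1}^{v'}$ is at most $\mathbb E[\chi_v\chi_{v'}\mid\mathcal G_i]$. A bridge that is live for only one of the two states contributes a factor of conditional mean one. By (15) and conditional independence,
$$\mathbb E[w_{i+1}\mid\mathcal G_i]\le w_i\exp\big(e^{2\beta/\theta_{i+1}}\,\Xi_i\big).$$

On $\{\Xi_i\le\delta_i^2\}$, the exponential is at most $1+\delta_i$, by (8). The complementary event has measure at most $\delta_i^8$, because $\int\Xi_i=c_i(v,v')\le\delta_i^{10}$. On that event we use $w_{i+1}\le\delta_i^{-4}$. Thus
$$\int w_{i+1}\le(1+\delta_i)\int w_i+\delta_i,\qquad\text{and so}\qquad\int w_k\le\int q_0^{v'}+4K\delta_0 .$$

On $\mathcal A_v\cap\mathcal A_{v'}$,
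$$\Lambda_k^v\Lambda_k^{v'}=\Lambda_J^v\,\exp\Big(-\bar u\int(q_0^{v'}-1)\Big)\prod_{\omega\in\Pi}w_k(\omega).$$
Bound $\Lambda_J^v$ by (c). Since $\mathbb E\prod_\Pi w_k=\exp(\bar u\int(w_k-1))$ and $4Ku\delta_0\le1$, we obtain
$$\mathbb E\big[\Lambda_k^v\Lambda_k^{v'}\mathbf 1_{\mathcal A_v\cap\mathcal A_{v'}}\big]\le\exp\big\{(1-3\varepsilon)h_J+2\varepsilon^2u+1\big\}. \tag{21}$$

Let $Z=\sum_v\nu(v)\Lambda_k^v\mathbf 1_{\mathcal A_v}$. We have $(1-3\varepsilon)h_{i+1}\le(1-13\varepsilon^2)h_i$ and $(1-3\varepsilon)h_1\le\varepsilon^2u$. Hence (20) and (21) give
$$\mathbb EZ^2\le Ke^{3\varepsilon^2u+1}.$$
Together with (18) and the Cauchy–Schwarz inequality, this gives $\mathbb P(Z>0)\ge e^{-4\varepsilon^2u}$.

If $Z>0$, some state is visited by at most $2\varepsilon^3u$ tours. Now delete each tour independently with probability $\varepsilon$. All of these tours are deleted with probability at least $\varepsilon^{2\varepsilon^3u}\ge e^{-\varepsilon^2u}$. Therefore
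$$p\big((1-5\varepsilon)u\big)\ge e^{-5\varepsilon^2u}.$$
The last inequality of Proposition 1 gives $\mathbb E\mathcal C\ge(1-C\varepsilon)u$. ∎

### Proof of Theorem 1

If the algorithm stops in step 0, then (1) follows from Proposition 1.

Suppose that a value $u$ is accepted. Then $\mu(S)>1/12$. By Proposition 2(ii), the unsafe states have mass at least $1/24$. Proposition 5 gives
$$\mathbb E\mathcal C\ge(1-C\varepsilon)u. \tag{22}$$

Suppose that $u$ is rejected. The final total weight is at most $n(5/4)^R\le2^{R/2}$. So each state belonged to $S$ in at most half of the rounds. Any uncovered state is thus regular and safe for at least half of the $R$ measures. Averaging Proposition 4 over the rounds gives $p((1+C_0\varepsilon)u)\le2\varepsilon$. By Proposition 1,
$$\mathbb E\mathcal C\le(1+C\varepsilon)u. \tag{23}$$

By (22), the algorithm stops at a value $u=O(\log n)$. This value is rejected, and either it equals $u_0$ or $u/(1+\varepsilon)$ was accepted. Hence
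$$|u-\mathbb E\mathcal C|\le C\varepsilon\,\mathbb E\mathcal C+Cu_0 .$$
Proposition 1 and a rescaling of $\varepsilon$ give (1).

We turn to the running time. Beyond step 0 we have $\varepsilon^{-1}\le(\log n)^{1/10}$. By (9), the number of vectors $\lambda$ is $n^{o(1)}$. The numbers of levels, rounds and candidate values $u$ are also $n^{o(1)}$. For each state and each $\lambda$, formula (6) requires at most $K$ matrix inversions. Depths and regularity are read from the matrices $g_j$ in $O(Kn^3)$ operations. The total is $n^{4+o(1)}$.

For rational input, replace $N_j$ and $\delta_j$ by rational approximations within a factor $1+1/n$. The estimates above tolerate this change. The matrices $g_j$, the depths and regularity are then computed exactly.

Each step of (4)–(5) has Lipschitz constant at most exponential in a polynomial of the input length. So polynomially many bits suffice to compute $u\Phi_v(\lambda)$ within $\varepsilon/4$. Declare $v$ safe if one of the computed values is at least $1-\varepsilon/2$. A state declared unsafe is then unsafe. A state declared safe satisfies $u\Phi_v(\lambda)\ge1-\varepsilon$ for some $\lambda$, which changes only the constant in (14). ∎

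### Proof of Corollary 1

Put $\tau=t_{\rm hit}\log\log n$. A first run with $\varepsilon=1/2$ returns a number $\widehat t$ such that $\widehat t+\tau$ is within constant factors of $t_{\rm cov}$. Run the algorithm again with $\varepsilon$ of order $(\tau/(\widehat t+\tau))^{1/11}$, and apply (1). ∎

### Proof of Corollary 2

Proposition 5 gives $u_*\le\max\{u_0,(1+C\varepsilon)\mathbb E\mathcal C\}$. By Proposition 2(ii), steps 1 to 3 of Algorithm 1 reject every $u>u_*$. Hence (23) gives $\mathbb E\mathcal C\le(1+C\varepsilon)u_*$. The claim follows from Proposition 1. ∎
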